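\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NPpoly}{\mathsf{NP/poly}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\TQBF}{\mathsf{TQBF}}
\DeclareMathOperator{\Ch}{\mathsf{Ch}}
\DeclareMathOperator{\Enc}{\mathsf{Enc}}
\DeclareMathOperator{\Dec}{\mathsf{Dec}}
\DeclareMathOperator{\poly}{\mathsf{poly}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\op}{op}

\theoremstyle{definition}
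\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title{Near-Optimal Codes for General Synchronization Channels\\ Are Hard to Encode}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{Dobrushin channel} replaces each input symbol, independently, by a random string. For many such channels there are codes within $\eps$ of capacity whose algorithms run in quasi-linear time for each fixed $\eps$. We ask whether the complexity can always be made polynomial in $1/\eps$ as well, as polar codes make it on symmetric memoryless channels. We show that it cannot, unless the polynomial hierarchy collapses. We construct one fixed Dobrushin channel, with finite alphabets, rational probabilities and at most three output letters per input symbol, for which encoders of size $\poly(1/\eps)$ would imply $\PSPACE\subseteq\NPpoly$. This holds even if the decoder is computationally unbounded. Under the exponential version of the assumption, encoders need size $2^{\eps^{-\Omega(1)}}$, which is optimal up to the power of $\eps$. Some assumption is necessary: if $\PSPACE\subseteq\Ppoly$, then every finitely described Dobrushin channel has encoders and decoders of size $\poly(1/\eps)$. The lower bound extends to a fixed indecomposable finite-state channel.

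The capacity of our channel is a known integer, and an input approaches it only if the output is locally almost uniform. We show that making the output uniform forces the sender to act as the prover in interactive proofs of every size. The main technical step is an exact cancellation that lets all of these proofs share one string over a fixed alphabet.
\end{abstract}

\section{Introduction}
Dobrushin \cite{dob} extended Shannon's coding theorem to channels that replace each input symbol by an independent random string and concatenate the results. Deletion channels, insertion channels and repeat channels all belong to this class (see \cite{survey} for a survey). His theorem is not constructive, and a central goal in the area has been to make it efficient.

There has been much progress toward this goal. Tal et al.\ \cite{tpfv} and Pfister and Tal \cite{pt} adapted polar codes to channels with deletions and insertions. Rubinstein \cite{rubin} used concatenation to approach the capacities of the deletion and Poisson repeat channels. Pernice, Li and Wootters \cite{plw} did so for all square-integrable repeat channels, with linear-time encoding and quasi-linear-time decoding, and sketched an extension to a wider class of Dobrushin channels. Con and Ribeiro \cite{cr} treated errors correlated with the input. In these results the gap $\eps$ to capacity is a constant. The codes contain a component, an inner code or a hidden-Markov input process, whose size is not bounded by a polynomial in $1/\eps$.

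Classical concatenated codes have the same drawback on memoryless channels, and there it has been removed. On binary-input symmetric channels, polar codes have block length and complexity $\poly(1/\eps)$ \cite{gx,hau}, a property called \emph{polynomial gap to capacity}. Guruswami, Nakkiran and Sudan \cite{gns} obtained it for additive channels with hidden-Markov noise. It is therefore natural to hope for a polynomial-gap version of Dobrushin's theorem, and of the coding theorem for indecomposable finite-state channels.

In this paper, we show that neither exists unless $\PSPACE\subseteq\NPpoly$. That inclusion would collapse the polynomial hierarchy \cite{yap}. We give a single finite channel on which merely \emph{sampling} an input within $\eps$ of capacity yields nondeterministic circuits for a $\PSPACE$-complete problem on inputs of length $\eps^{-\Omega(1)}$. Codes of block length $\poly(1/\eps)$ do exist for this channel, so the obstruction is purely computational. Together with an upper bound, this nearly determines what a polynomial-gap theorem would amount to:
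\[
\PSPACE\subseteq\Ppoly\ \Longrightarrow\
\begin{array}{c}\text{every finite Dobrushin channel has}\\ \text{encoders and decoders of size }\poly(1/\eps)\end{array}
\ \Longrightarrow\ \PSPACE\subseteq\NPpoly .
\]
To our knowledge, this is the first superpolynomial lower bound, under a standard assumption, on the cost of approaching the capacity of a fixed finite channel with bounded memory. The channel is artificial and its input alphabet is a large constant. We prove no lower bound for repeat channels or for the other binary-input channels of \cite{plw}. For those, the result says that a polynomial-gap construction must use more than the independence and boundedness of the errors.

The idea is as follows. Each input symbol is a \emph{tile} that emits a random string of length at most three, and all tiles are equally far from uniform. Approaching capacity then means arranging the tiles so that the output is nearly uniform. At certain places every tile emits a small bias, which we read as the initial configuration of a machine. Each transition of the machine has a tile that cancels the bias of one configuration and creates the bias of the next. The bias can be removed altogether only by carrying it to an accepting state. We let the machine be the verifier of the sum-check protocol, run on random instances of all sizes.

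\subsection{Organization}
Section~\ref{sec:prelim} collects definitions and known tools. Section~\ref{sec:main} states the main theorem, describes the channel, compares the approach with earlier work, and gives the proof. Section~\ref{sec:ext} extends the theorem to finite-state channels and derives an undecidability result. Standard arguments are deferred to Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Logarithms are in base 2, and $[n]=\{1,\dots,n\}$. The \emph{deficiency} of a distribution $P$ on a finite set $E$ is $\Def(P)=\log|E|-H(P)$, its divergence from uniform. We use the same notation for random variables. Circuits are Boolean, and their size counts output wires. A circuit \emph{samples} the distribution of its output on uniformly random bits. A nondeterministic circuit has extra witness inputs and accepts if some witness makes it output 1. We write $\TQBF$ for the $\PSPACE$-complete language of true quantified Boolean formulas. Implicit constants may depend on the channel.

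\subsection{Basic Concepts}
\begin{defn}
A \emph{finite Dobrushin channel} $\Ch$ consists of finite alphabets $\cA$ and $\Sigma$ and, for each $a\in\cA$, a finitely supported distribution $W_a$ on $\Sigma^*$ with rational probabilities. On input $x\in\cA^n$, the output $\Ch x$ is the concatenation of independent samples from $W_{x_1},\dots,W_{x_n}$.
\end{defn}
The output alphabet can always be made binary by writing its letters as bit strings of equal length.

A code is a pair of maps $\Enc:\{0,1\}^k\to\cA^n$ and $\Dec:\Sigma^*\to\{0,1\}^k$, and its rate is $k/n$. The capacity $Cap(\Ch)$ is the supremum of the rates attainable with vanishing average failure probability as $n\to\infty$. By Fano's inequality,
\begin{equation}\label{eq:fano}
Cap(\Ch)\le\limsup_{n\to\infty}\frac1n\sup_{X\in\cA^n}I(X;\Ch X),
\end{equation}
where the supremum is over random inputs.

\begin{defn}
An \emph{$\eps$-code} is a code with block length $n\ge1/\eps$, rate at least $Cap(\Ch)-\eps$, and average failure probability at most $\eps$.
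\end{defn}

\subsection{Interactive Proofs}
We use the arithmetization behind $\mathsf{IP}=\PSPACE$ \cite{lfkn,shamir}, in the form due to Shen \cite{shen}. The appendix recalls the proof. We write $x^{j\gets t}$ for the vector $x$ with its $j$th coordinate replaced by $t$.

\begin{lem}\label{lem:arith}
There is a constant $c_0>0$ such that the following holds for all large $\ell$. Let $\F$ be the field with $2^\ell$ elements. There are polynomials $G_0,\dots,G_T$ over $\F$ in $d$ variables, of degree at most 3 in each variable, with $d\le T\le|\F|/6$, such that:
\begin{enumerate}
\item $G_0(x)$ is computable in space $O(\ell)$, given read access to $x$.
\item For each $i\in[T]$ there is an index $j=j(i)$ with
\[
G_i(x)=\op_i\big(x_j,\,G_{i-1}(x^{j\gets0}),\,G_{i-1}(x^{j\gets1})\big),
\]
where $\op_i(t,a,a')$ is one of $aa'$, $a+a'-aa'$ and $(1-t)a+ta'$. The data $d,T,j(i),\op_i$ are computable in space $O(\ell)$.
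\item $G:=G_T$ is multilinear. For every string $a$ of length at most $2^{c_0\ell}$, we have $G(a10\cdots0)=\1[a\in\TQBF]$.
\end{enumerate}
\end{lem}

\begin{thm}[Goldwasser and Sipser \cite{gs}]\label{thm:gs}
Let $E\subseteq\{0,1\}^r$ be recognized by a circuit of size $S$, and let $p>0$ and $j\ge1$. There is a protocol, with a verifier of size $\poly(S,r,j)$, in which the verifier sends random bits and the prover replies once. The prover can make the verifier accept with probability at least $1-2^{-j}$ if $|E|\ge2p\,2^r$, and with probability at most $2^{-j}$ if $|E|\le p\,2^r$.
\end{thm}
A bounded-error protocol of this form for a language gives a nondeterministic circuit of polynomially larger size, by repeating the protocol and fixing the random bits.

\subsection{Shearer's Distribution}
Let $\cR$ be a finite set of \emph{resources}. Consider finitely many \emph{pieces} $\gamma$, each with a weight $p_\gamma\ge0$ and a nonempty \emph{claim} $C(\gamma)\subseteq\cR$. A family $\cF$ of pieces is \emph{compatible} if their claims are pairwise disjoint. We write $C(\cF)$ for the union of the claims and $p^\cF=\prod_{\gamma\in\cF}p_\gamma$. For $\cV\subseteq\cR$, let
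\[
Z(\cV)=\sum_{\cF\text{ compatible},\ C(\cF)\subseteq\cV}(-1)^{|\cF|}p^\cF .
\]
The following distribution is due to Shearer \cite{shearer} (see also \cite{ss}). The appendix includes the short proof.

\begin{lem}\label{lem:shearer}
Suppose that $\sum_{\gamma:\,r\in C(\gamma)}2^{|C(\gamma)|}p_\gamma\le1$ for every $r\in\cR$. Then the formula $\pr(\bF=\cF)=p^\cF Z(\cR\setminus C(\cF))$ defines a random compatible family $\bF$. It satisfies $\pr(\bF\supseteq\cF)=p^\cF$ for every compatible $\cF$.
\end{lem}

\section{Main Result}\label{sec:main}
\begin{thm}\label{thm:main}
There are a finite Dobrushin channel $\Ch$ and a constant $c_1>0$ such that the following holds for all small $\eps$. If an $\eps$-code for $\Ch$ has an encoder of circuit size $S$, then $\TQBF$ has nondeterministic circuits of size $S^{O(1)}$ at every input length $N\le\eps^{-c_1}$. In particular:
\begin{enumerate}
\item Unless $\PSPACE\subseteq\NPpoly$, the channel does not have $\eps$-codes with encoders of size $\poly(1/\eps)$ for all small $\eps$.
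\item If $\TQBF$ requires nondeterministic circuits of size $2^{N^{\Omega(1)}}$, then the encoder of every $\eps$-code has size $2^{\eps^{-\Omega(1)}}$.
\end{enumerate}
The requirement of average failure probability at most $\eps$ may be replaced by maximal failure probability at most $1/2$. If the decoder also has size at most $S$, it may be replaced by average failure probability at most $1/8$.
\end{thm}
Under the assumption in item 2, codes with encoders of size $\poly(n)$ thus stay at least $(\log n)^{-O(1)}$ below capacity. The next theorem shows that item 2 is optimal up to the power of $\eps$, and that an unconditional version of item 1 would separate $\PSPACE$ from $\Ppoly$. Its proof combines standard tools and is in the appendix.

\begin{thm}\label{thm:upper}
Every finite Dobrushin channel has $\eps$-codes of block length $\poly(1/\eps)$ whose encoders and decoders are computable in space $\poly(1/\eps)$. Hence they are computable in time $2^{\poly(1/\eps)}$, and by circuits of size $\poly(1/\eps)$ if $\PSPACE\subseteq\Ppoly$.
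\end{thm}

We describe the channel in Section~\ref{sec:construction}, discuss related techniques in Section~\ref{sec:comparison}, and prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

\subsection{Construction}\label{sec:construction}
We first define a machine model, then associate a channel with any such machine, and finally specify the machine.

\paragraph{Crawlers.}
A \emph{crawler} is a one-head machine with a finite state set $Q$ and a tape indexed by $\Z$. The tape has three tracks: a read-only \emph{map} $\omega\in\{0,1,2\}^\Z$, the \emph{data} $z\in\{0,1\}^\Z$, and a work track. The work alphabet $\Gamma$ has size a power of two and does not contain the blank.

A \emph{configuration} is a tuple $c=(J,w,t,q)$. Here $J$ is a finite interval, $w\in\Gamma^J$ is the content of the work track, $t\in J$ is the head position, and $q\in Q$. The work track is blank outside $J$, and we put $|c|=|J|$. Every work symbol carries two flags, which say whether its cell is the first and whether it is the last cell of $J$.

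A \emph{pattern} is what a configuration shows in a \emph{window} of two adjacent cells containing its head: the state, the position of the head in the window, and the two work cells. Because of the flags, the scanned symbol determines whether the other cell of the window is blank.

The crawler has finitely many \emph{rules}. A rule $\rho$ applies when the configuration shows a specified pattern $P$ and the scanned map symbol has a specified value. There are three kinds.
\begin{itemize}
\item A \emph{work rule} replaces $P$ by a pattern $P'$ in the same window.
\item A \emph{data rule} also requires the scanned data bit to have a specified value $\beta$. It replaces $P$ by a pattern $P'$ with the same head position, and redraws the bit from a distribution $\pi$, which is a point mass or uniform.
\item An \emph{accepting rule} ends the run.
\end{itemize}
Work and data rules must turn configurations into configurations. A \emph{prover} chooses among the applicable rules, and the run rejects if there is none. A pair $(c,\rho)$ in which $c$ shows the pattern of $\rho$ is a \emph{move}.

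A crawler can carry its work space along the tape: it adds a cell at one end of $J$, shifts the word, and deletes a cell at the other end. By storing its displacement in binary, it can run any program using space $O(\ell)$ with access to the map and data within distance $2^{O(\ell)}$.

A \emph{source} is a cell $s$ with $\omega_s=2$. A run from $s$ starts with $z_s=0$ in the configuration $c_s=(\{s\},\#,s,q_0)$, where $\#\in\Gamma$ and $q_0\in Q$ are fixed.

\begin{defn}\label{def:tame}
A crawler is \emph{tame} with constant $A\ge2$ if the following holds for almost every uniformly random map $\omega$. Each source $s$ has a finite set $R_s\ni s$ of reserved cells and an \emph{honest} strategy, both chosen in a shift-invariant way, and the sets $R_s$ are pairwise disjoint. When $z_s=0$ and the other data bits in $R_s$ are uniform, the honest run from $s$ has these properties.
\begin{enumerate}
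\item[(T1)] It depends on no data outside $R_s$, applies data rules only in $R_s$, and accepts within a number of steps bounded in terms of $\omega$ and $s$.
\item[(T2)] Its first step overwrites $\#$ and sets $z_s=1$. Afterwards $\#$ never appears and $z_s$ never changes.
\item[(T3)] Every configuration $c$ that it visits lies within distance $A^{|c|}$ of $s$. Moreover $\mu_s(c,\rho,z)\le A^{|c|}$, where
\[
\mu_s(c,\rho,z):=2^{|R_s|-1}\,\E\big[\text{number of times it makes the move $(c,\rho)$ while the data agree with $z$ on $R_s$}\big].
\]
\end{enumerate}
\end{defn}

\paragraph{Tiles.}
Fix a crawler and an integer $\eta\ge4$, and put $\theta=\eta^{-2}$. An output letter is a tuple
\[
(\omega,z,u,h)\in\{0,1,2\}\times\{0,1\}\times\Gamma\times\{-1,1\}^Q .
\]
We call $\omega,z,u$ the \emph{tape symbols} and the $h^q$ the \emph{head bits}. Subscripts denote cells. For a configuration $c=(J,w,t,q)$, define a function of the output by
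\[
f_c=h_t^q\prod_{i\in J}\theta\,\1[u_i=w_i].
\]
For a pattern $P$ in a window, define $f_P$ by the same formula, with the product over its nonblank cells. For a cell $t$ and a set of cells $V$, let
\[
\sigma_t=\theta\,\1[\omega_t=2,\ z_t=0,\ u_t=\#]\,h_t^{q_0},\qquad B_V=\prod_{t\in V}(1+\sigma_t).
\]
For a rule $\rho$ whose scanned cell is $t$, let
\[
g_\rho=\begin{cases}
f_{P'}-f_P&\text{for a work rule},\\
\pi(z_t)f_{P'}-\1[z_t=\beta]f_P&\text{for a data rule},\\
-f_P&\text{for an accepting rule}.
\end{cases}
\]
A \emph{tile} is a distribution on the letters in an interval $V$ of at most three cells. It prescribes the values of some tape symbols. The others are \emph{erased}, meaning that they are independent and uniform. Given the tape symbols, the head bits have density
\[
B_V+\eta g
\]
with respect to the uniform distribution. We use the following tiles, with all possible choices of the prescribed values.
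\begin{enumerate}
\item \emph{Idle tiles} have length 1 and $g=0$. They erase nothing.
\item \emph{$\rho$-tiles}, for each rule $\rho$, have length 2 and $g=g_\rho$. They erase both symbols $u_i$, and also the scanned data bit if $\rho$ is a data rule. The scanned map symbol must be the one that $\rho$ requires.
\item \emph{Pair tiles} have length 2 or 3 and $g=\pm\theta^2h_i^qh_j^{q'}$, where $i$ and $j$ are the first and last cells and $q,q'\in Q$. They erase nothing.
\end{enumerate}
These are probability densities, because $B_V\ge(15/16)^3>1/2\ge\eta|g|$ and $g$ has mean zero over the head bits.

\paragraph{The channel.}
We equalize the deficiencies of the tiles with the next lemma, which is proved in the appendix.
\begin{lem}\label{lem:pad}
If $P$ is a rational distribution on a finite set, then for every large integer $K$ one can compute a rational distribution $P^\circ$ on a finite set with $\Def(P)+\Def(P^\circ)=K$.
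\end{lem}
Choose one $K$ that works for all tiles. After taking products with uniform distributions, we may assume that all the $P^\circ$ are distributions on the same cyclic group. Add to each output letter a \emph{pad} from this group. An input symbol of $\Ch$ consists of a tile $P$ and a group element $r$. It emits a sample of $P$ with independent pads. The first pad has law $P^\circ$ shifted by $r$, and the others are uniform. Thus every input symbol $a$ emits a string of a fixed length $|a|\le3$, and
\begin{equation}\label{eq:K}
\Def(W_a)=K.
\end{equation}
The receiver does not see the boundaries between tiles.

\paragraph{The sum-check crawler.}
Let $\ell_0$ be a large constant. Starting from a source $s$, our crawler does the following.
\begin{enumerate}
\item It overwrites $\#$, sets $z_s=1$, and extends $J$ across the run of ones that follows $s$ on the map. If this run has length $4\ell$ for some $\ell\ge\ell_0$, then $s$ has \emph{level} $\ell$. Otherwise the crawler accepts. From now on it keeps $\ell\le|c|=O(\ell)$, and we use the notation of Lemma~\ref{lem:arith}.
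\item It checks that the interval $(s,s+3^{3\ell}]$ contains no source of level $\ell$, and that the map has at least $d$ occurrences of $01^\ell0$ in this interval. If a check fails, it accepts. Otherwise $s$ is \emph{active}. The data bits under the ones of the first $d$ occurrences then form a point $x\in\F^d$.
\item The prover writes an element $v\in\F$. The crawler goes to a configuration $c(v)$ that depends only on $s,\ell,v$. There it applies the \emph{announcement rule} $\rho^*$, a work rule that is used nowhere else. The configurations $c(v)$ have the same interval and differ only in work symbols outside the window of $\rho^*$. Different states are used before and after the announcement.
\item For $i=T,\dots,1$, with $j=j(i)$, the prover writes a univariate polynomial $\varphi$ of degree at most 3. The crawler rejects unless $v=\op_i(x_j,\varphi(0),\varphi(1))$. It then redraws the $\ell$ data bits of $x_j$ uniformly and sets $v=\varphi(x_j)$.
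\item It accepts if $v=G_0(x)$, and rejects otherwise.
\end{enumerate}
The channel in Theorem~\ref{thm:main} is the channel of this crawler, for a large constant $\eta$.

\subsection{Technical Comparison With Earlier Work}\label{sec:comparison}
\paragraph{Computing the Capacity.}
Elkouss and P\'erez-Garc\'ia \cite{ep} showed that the capacity of a given finite-state channel cannot be approximated by any algorithm. Their channels have long-term memory. Related results appear in \cite{bsp} and, with feedback, in \cite{agarwal,majumdar}. In these works the hard instance is part of the description of the channel, and the task is to find a number. Our channel is fixed, its capacity is known, and the task is to produce codewords.

\paragraph{Hardness of Coding.}
Yasunaga \cite{yasunaga} studies the limits of correcting additive errors drawn by an efficient sampler, and \cite{gns} reduces learning parity with noise to the compression of an \emph{unknown} hidden-Markov source. In both settings the description or the memory of the noise process grows with the instance. Here it has constant size. The inner codes of \cite{plw,rubin} exist because some input of constant length is nearly optimal. We show that on our channel no such input is easy to generate.

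\paragraph{Translation-Invariant Systems.}
Hard problems have been encoded into fixed translation-invariant tiling problems and Hamiltonians \cite{gi}, including into the digits of an energy density \cite{ai,wc}. We borrow the idea of running computations at all scales. Those systems are quantum or two-dimensional, and local constraints check a computation that is written out in full. A classical string has no room for this. In our construction a codeword displays isolated steps of computations, and consistency is enforced only through the entropy of the output.

\paragraph{Borrowed and New Ingredients.}
The use of one polynomial that is both checkable by sum-check and randomly self-reducible follows Trevisan and Vadhan \cite{tv}. Interpolation along a random line is from \cite{bf}. The functions $\mu_s$ and the potentials below are the usual primal and dual variables of a Markov decision process \cite{puterman}. What is new is their realization by a channel, and in particular Claim~\ref{cl:cancel}. Every long computation must pass through many short ones, and even a tiny constant error from these collisions would hide the large instances. Pair tiles cancel the collisions exactly, and they cannot help to cancel a single computation.

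\subsection{Proof of Correctness}\label{sec:proof}
The proof has three parts. We show that inputs with information rate near $K$ have nearly uniform outputs. We then show that the capacity equals $K$. Finally, we show that nearly uniform outputs reveal the values of $G$.

By \eqref{eq:K}, if $X$ is a random string of input symbols whose output $Y$ has a fixed length, then
\begin{equation}\label{eq:info}
I(X;Y)=K\,\E|X|-\Def(Y),
\end{equation}
where $|X|$ is the number of input symbols.

\begin{lem}\label{lem:window}
For the channel of any crawler, $Cap(\Ch)\le K$. Suppose that $X\in\cA^n$ satisfies $I(X;\Ch X)\ge(K-\eps)n$, with $n\ge1/\eps$. Then for every $M\le n$ there is an interval of $M$ cells in $[n]$ on which the output is within total variation distance $O(M^{1/2}\eps^{1/4})$ of uniform.
\end{lem}
\begin{proof}
The length of $Y=\Ch X$ is determined by $X$ and lies in $[n,3n]$. Apply \eqref{eq:info} conditionally on this length. Deficiency is convex and does not increase under taking marginals, so
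\[
I(X;Y)\le\log(3n)+Kn-\Def(Y_1,\dots,Y_n).
\]
With \eqref{eq:fano}, this gives the first assertion. For the second, $\Def(Y_1,\dots,Y_n)\le\eps n+\log(3n)=O(\sqrt\eps\,n)$. By subadditivity of entropy, one of $\lfloor n/M\rfloor$ disjoint intervals has deficiency $O(M\sqrt\eps)$. Now apply Pinsker's inequality.
\end{proof}

The next proposition is the main technical step.

\begin{prop}\label{prop:cap}
If the crawler is tame and $\eta$ exceeds a constant computable from the crawler and $A$, then $Cap(\Ch)=K$.
\end{prop}
\begin{proof}
We construct a random tiling of $[M]$ whose output has deficiency $o(M)$. Draw a uniform map $\omega$ on $\Z$ and condition on it. Call a source $s\in[M]$ \emph{resolved} if $[M]$ contains $R_s$ and all configurations and windows of its honest runs. By (T1) and shift invariance, the expected number of unresolved sources is $o(M)$.

\emph{Terms and arrows.} Let $s$ be resolved, and let $(c,\rho)$ be a move of one of its honest runs, with $c=(J,w,t,q)$ and window $V$. Put
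\begin{equation}\label{eq:b}
b=\mu_s(c,\rho,z)\prod_{i\in J\setminus V}\theta\,\1[u_i=w_i].
\end{equation}
For a data rule, $\mu_s$ is evaluated here with $z_t$ replaced by $\beta$. The product $b\,g_\rho$ is a sum of at most two \emph{terms} of the form $\kappa(z)f_{c'}$. In one term $c'=c$, and $-\kappa(z)$ counts the departures from $(c,z)$ by this move. In the other, which is absent for accepting rules, $c'$ is the successor of $c$, and $\kappa(z)$ counts the arrivals at $(c',z)$ by this move. Both counts are expectations normalized as in (T3).

We regard $\sigma_s=\1[z_s=0]f_{c_s}$ as one more term of $s$, which counts the start of the run. An honest run leaves every configuration that it enters. Hence, for each $s$ and $c'$,
\begin{equation}\label{eq:flow}
\text{the terms of $s$ with configuration $c'$ sum to zero.}
\end{equation}

For a term of a move, the window $V$ contains the head of $c'$. So either $V$ lies inside the interval of $c'$, or it protrudes by one cell and the head is at that end of the interval. In the second case we call the term an \emph{arrow}, pointing toward the protruding cell.

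\emph{Pieces.} The resources are the cells of $[M]$ and one token for each source. Each piece $\gamma$ has a set of cells $V_\gamma$, a tile function $g_\gamma$ on $V_\gamma$, and a coefficient $b_\gamma\ge0$. Its \emph{value} is $b_\gamma g_\gamma$.
\begin{itemize}
\item Each triple $(s,c,\rho)$ as above gives a \emph{move piece}. It claims $J\cup V$ and the token of $s$. It has $V_\gamma=V$, $g_\gamma=g_\rho$, and the coefficient \eqref{eq:b}.
\item Suppose that two arrows $\kappa f_c$ and $\kappa'f_{c'}$ of different sources point at each other, and that their intervals are disjoint with $e\in\{0,1\}$ cells between them. They give a \emph{pair piece}, which claims both intervals, the $e$ cells, and both tokens. Its value is $-(-1)^e\kappa\kappa'f_cf_{c'}$. The set $V_\gamma$ extends from one head to the other, and $g_\gamma$ is the pair tile function whose sign makes $b_\gamma\ge0$. Such a sign exists because neither $\kappa$ nor $\kappa'$ changes sign.
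\end{itemize}
The coefficient $b_\gamma$ depends on $u$ only in the cells that $\gamma$ claims, and on $z$ only in the sets $R_s$ whose tokens it claims. It does not depend on the symbols that the tile of $\gamma$ erases.

Put $p_\gamma=b_\gamma/\eta$. We check the hypothesis of Lemma~\ref{lem:shearer} for all $(z,u)$. Let $\gamma$ claim $r$ resources, and let $m$ be $|c|$ for a move piece and $|c|+|c'|$ for a pair piece. Then $m\le r\le3m$. By (T3), a term with configuration $c$ has $|\kappa|\le A^{|c|+1}$, and so in both cases
\[
p_\gamma\le A^r\theta^{\max(m-2,0)+1/2}\le A^r\theta^{m/4}\le(A\theta^{1/12})^r .
\]
By the distance bound in (T3), a given resource is claimed by at most $A_1^r$ pieces with $r$ resources, where $A_1$ is computable from the crawler and $A$ and does not depend on $\theta$. It therefore suffices that $4AA_1\theta^{1/12}\le1$.

\emph{The tiling.} Draw $z$ and $u$ uniformly on $[M]$, and then draw $\bF$ from Lemma~\ref{lem:shearer}. For each $\gamma\in\bF$, place on $V_\gamma$ the tile with function $g_\gamma$. Place idle tiles on the remaining cells. All prescribed tape symbols are taken from $(\omega,z,u)$. Choose the shifts of the pads independently and uniformly, so that the pads are uniform and independent of the rest of the output.

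The probability $p^\cF Z(\cR\setminus C(\cF))$ does not depend on any symbol erased by a tile of $\cF$. This follows from the dependence of the coefficients noted above, since claims are disjoint and the sets $R_s$ are disjoint. So erasing does not change the joint law of $(z,u,\bF)$, and we may identify $(z,u)$ with the output symbols. Write $V(\cF)=\bigcup_{\gamma\in\cF}V_\gamma$. The density of the output $(z,u,h)$ with respect to the uniform distribution is
\begin{equation}\label{eq:density}
\E\Big[B_{[M]\setminus V(\bF)}\prod_{\gamma\in\bF}(B_{V_\gamma}+\eta g_\gamma)\ \Big|\ z,u\Big]
=\sum_{\cF\text{ compatible}}B_{[M]\setminus V(\cF)}\prod_{\gamma\in\cF}b_\gamma g_\gamma .
\end{equation}
Here we expanded the product and used $\pr(\bF\supseteq\cF)=p^\cF$.

Now expand $B_{[M]\setminus V(\cF)}$ too. For each source $t$, regard $\sigma_t$ as the value of a \emph{source piece} that claims the cell $t$ and the token of $t$. Suppose that this piece conflicts with a piece $\gamma$ and that $t\notin V_\gamma$. By (T2), the value of $\gamma$ vanishes when $u_t=\#$ if they share the cell, and when $z_t=0$ if they share the token. In both cases $\sigma_tb_\gamma g_\gamma=0$. Hence \eqref{eq:density} is the sum, over all compatible families of move, pair and source pieces, of the product of their values.

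\begin{claim}\label{cl:cancel}
The families that contain no unresolved source contribute exactly 1 to this sum.
\end{claim}
\begin{proof}
The sum does not change if pieces with the same claim are merged by adding their values, or split in the same way. Split every move piece into its terms. Define the \emph{tight copy} of a term to have the same value, but to claim only the token and the interval of its configuration. A term that is not an arrow coincides with its tight copy.

By \eqref{eq:flow}, we may add the negatives of all tight copies as new pieces without changing the sum. This cancels every term that is not an arrow, including the resolved source pieces. Each arrow can now occur in three ways: claiming its protruding cell, with sign $+$; not claiming it, with sign $-$; or as half of a pair piece.

Group the nonempty families by the set of arrows that occur in them. These arrows have distinct sources and disjoint intervals, and we order them from left to right. The way in which an arrow occurs affects only the gap that it points into. The contribution of the group is therefore the product of the values of the arrows and one factor for each gap. We show that some factor is zero.

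If the first arrow points left, or the last points right, the outer gap has factor $1-1=0$. Otherwise two consecutive arrows point at each other, across a gap of $e$ cells. We add up the cases in which neither, one, or both of them claim the protruding cell, and then the pair piece. The factor is
\[
1-0+0-1\quad(e=0),\qquad 1-2+0+1\quad(e=1),\qquad 1-2+1+0\quad(e\ge2),
\]
which is zero in each case. Only the empty family remains.
\end{proof}

A family that contains an unresolved source $t$ has the head bit $h_t^{q_0}$ as a factor exactly once. So its contribution vanishes when we average over that bit. Given $\omega$, the rest of the output is thus exactly uniform once we discard one bit for each unresolved source. The map is uniform too, so $\Def(Y)=o(M)$. By \eqref{eq:info}, our tiling $X$ satisfies $I(X;Y)\ge K\,\E|X|-o(M)$, and $\E|X|\ge M/3$.

Every tiling of $[M]$ emits exactly $M$ letters. Sending such tilings one after another therefore gives a memoryless channel. Apply Shannon's theorem to it with the cost function $|X|$, and extend the codewords to equal length by symbols whose outputs the decoder ignores. This gives $Cap(\Ch)\ge I(X;Y)/(\E|X|+1)$, which tends to $K$ as $M\to\infty$.
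\end{proof}

\begin{lem}\label{lem:crawler}
The sum-check crawler is tame. If the prover announces $v\ne G(x)$, it rejects with probability at least $1/2$ under every strategy. On a uniform map, a given cell is an active source of level $\ell\ge\ell_0$ with probability $2^{-O(\ell)}$.
\end{lem}
\begin{proof}
Let $R_s$ consist of $s$ and, if $s$ is active, the cells that hold $x$. These sets are disjoint, because different levels use runs of different lengths, and active sources of the same level use disjoint intervals. The honest prover writes $v=G(x)$ and $\varphi(t)=G_{i-1}(x^{j\gets t})$. Then (T1) and (T2) hold.

In step 1 we have $s\in J$ and $\mu_s\le1$. Afterwards $|c|\ge\ell$, and the crawler stays within distance $2^{O(\ell)}$ of $s$. The honest run tosses at most $T\ell$ coins, in cells determined by $\omega$, so the data on $R_s\setminus\{s\}$ are uniform after each toss. Between tosses the data are constant and the next step is a function of the configuration, so no configuration repeats. Hence $\mu_s\le T\ell+1=2^{O(\ell)}$, which proves (T3).

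If $v\ne G_i(x)$ and the test in step 4 passes, then $\varphi$ is not the honest polynomial. The two agree at no more than three points, so the new value of $v$ differs from $G_{i-1}(x)$ except with probability $3/|\F|$. The crawler therefore accepts a false announcement with probability at most $3T/|\F|\le1/2$.

A cell is a source of level $\ell$ with probability $2\cdot3^{-4\ell-2}$. Given this, the first check in step 2 fails with probability at most $3^{3\ell}\cdot3^{-4\ell}$. The interval contains $\Omega(3^{3\ell}/\ell)$ disjoint blocks that independently equal $01^\ell0$ with probability $3^{-\ell-2}$. Since $d\le2^\ell$, Chebyshev's inequality shows that the second check fails with probability $o(1)$.
\end{proof}

We now turn to arbitrary inputs. Fix a crawler, an interval $\Lambda$, a cell $s\in\Lambda$, and a set $\Omega$ of maps on $\Lambda$ with $\omega_s=2$. Assume that on these maps all runs from $s$, under all strategies, stay in $\Lambda$ and have $|c|\le m$. A \emph{position} $(\omega,c,z)$ is \emph{reachable} if $\omega\in\Omega$ and it occurs in such a run. A \emph{potential} is a function $U$ from positions to $[0,1]$ that vanishes on unreachable positions.

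If $\rho$ applies at a reachable position, its \emph{drift} $\Delta_\rho U$ is the expected change of $U$ when $\rho$ is applied, with $U=0$ after acceptance. At unreachable positions we define the drift to be zero. For a data rule, we always evaluate the drift after replacing the scanned bit by $\beta$.

For a move $(c,\rho)$ with $c=(J,w,t,q)$ and window $V$, let $E_{c,\rho}$ be the event that the input has a $\rho$-tile on $V$ and the output has $u_i=w_i$ for all $i\in J\setminus V$. Let $\lambda_{c,\rho}=\eta(|\Gamma|/\theta)^{|J\setminus V|}$, divided by 2 if $\rho$ is a data rule.

\begin{lem}\label{lem:potential}
Suppose that a random input always covers $\Lambda$, and that its output on $\Lambda$ is within total variation distance $\tau$ of uniform. Then every potential $U$ satisfies
\[
\E_{\mathrm{unif}}\big[\1[z_s=0]\,U(\omega,c_s,z)\big]+\sum_{(c,\rho)}\lambda_{c,\rho}\,\E\big[\1_{E_{c,\rho}}\,\Delta_\rho U(\omega,c,z)\big]\ \le\ \delta:=|\Lambda|\,2^{O(m)}\tau .
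\]
In the first expectation $(\omega,z)$ is uniform. In the others it is taken from the output.
\end{lem}
\begin{proof}
Consider the test function
\[
\Phi=\sum_cU(\omega,c,z)f_c^*,\qquad\text{where}\quad f_c^*=h_t^q\prod_{i\in J}\frac{|\Gamma|}{\theta}\1[u_i=w_i].
\]
It has mean zero under the uniform distribution, and $|\Phi|\le|\Lambda|2^{O(m)}$. Hence $\E\Phi\le|\Lambda|2^{O(m)}\tau$.

We bound $\E\Phi$ from below. Given the input and all tape symbols, the mean of $h_t^q$ is the coefficient of the monomial $h_t^q$ in the density of the tile covering $t$. This is its coefficient in $\sigma_t$, plus its coefficient in $\eta g_\rho$ if the tile is a $\rho$-tile. The function $g$ of a pair tile has degree two in the head bits and contributes nothing.

All contributions of the $\sigma_t$ are nonnegative. The one for $c=c_s$ is $|\Gamma|\,\1[u_s=\#,z_s=0]\,U(\omega,c_s,z)$. Its mean is within $|\Gamma|\tau$ of the first term in the lemma.

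Next consider a $\rho$-tile on a window $V$. Fix all tape symbols except those it erases, and average over the two erased symbols $u_i$. The contribution of $f_P$ to the mean of $f_c^*$ is zero unless $c$ and $P$ have the same head position, state and scanned symbol. In that case the flags ensure that the other cell of $V$ is blank in both or in neither, and in the latter case its symbols must agree as well. So the contribution is zero unless $c$ shows $P$ in $V$, and then it equals
\[
\prod_{i\in J\setminus V}\frac{|\Gamma|}{\theta}\1[u_i=w_i].
\]
The same holds for $P'$.

Thus the negative part of $g_\rho$ selects the reachable positions at which $\rho$ applies in $V$. The positive part selects all positions that show $P'$ in $V$. These include the successors of the former. Distinct configurations have distinct successors under $\rho$, and a configuration agrees with its successor outside $V$. We drop the other positions that show $P'$, since $U\ge0$. For a data rule, averaging over the erased bit turns the two parts into
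\[
\tfrac12\Big(\sum_{\beta'}\pi(\beta')\,U(\omega,c',z^{t\gets\beta'})-U(\omega,c,z^{t\gets\beta})\Big),
\]
where $c'$ is the successor of $c$. For every kind of rule, the move $(c,\rho)$ therefore contributes $\lambda_{c,\rho}\1_{E_{c,\rho}}\Delta_\rho U$. Summing over all tiles proves the lemma.
\end{proof}

Two choices of potential now give the hardness.

\begin{prop}\label{prop:extract}
For the channel of the sum-check crawler, there is an integer $C$ such that the following holds for all large $\ell$, with $M=2^{C\ell}$. Suppose that a circuit of size $S$ samples an input whose output on some fixed interval $\Lambda$ of $M$ cells is within total variation distance $M^{-2}$ of uniform. Then $\TQBF$ has nondeterministic circuits of size $\poly(S,M)$ at every length $N\le2^{c_0\ell}$.
\end{prop}
\begin{proof}
Let $s$ be the midpoint of $\Lambda$, and let $\Omega$ be the set of maps on which $s$ is an active source of level $\ell$. Let $\alpha$ be half the uniform probability of $\Omega$, so that $\alpha=2^{-O(\ell)}$ by Lemma~\ref{lem:crawler}. For large $C$, Lemma~\ref{lem:potential} applies with $m=O(\ell)$ and
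\[
\delta=2^{O(\ell)}/M\le\frac{\alpha}{120(d+1)}.
\]

Consider the following sampler. It generates the input and the tape symbols of the output on $\Lambda$. If $\omega\in\Omega$, $z_s=1$, and $E_{c(v),\rho^*}$ occurs for some $v$, it returns $(x,v)$, where $x$ is the point held in the data. There is at most one such $v$. Otherwise it returns nothing. The erased symbols come from alphabets whose sizes are powers of two, so this is a circuit of size $\poly(S,M)$ on uniform bits. Let $p(x,v)$ be the probability that it returns $(x,v)$. Note that $\lambda=\lambda_{c(v),\rho^*}$ does not depend on $v$, and that $(\omega,c(v),z)$ is reachable exactly when $\omega\in\Omega$ and $z_s=1$.

\emph{Most points are announced.} Let $\cB\subseteq\F^d$. Take $U=\1[x\in\cB]$ at reachable positions before the announcement, and $U=0$ after it. Before the announcement, $x$ does not change and the crawler cannot accept. So the drift is $-\1[x\in\cB]$ at the announcement and zero elsewhere. Lemma~\ref{lem:potential} gives
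\begin{equation}\label{eq:cover}
\lambda\sum_{x\in\cB}\sum_vp(x,v)\ge\alpha\frac{|\cB|}{|\F|^d}-\delta .
\end{equation}

\emph{Few announcements are false.} Take $U=0$ before the announcement. At reachable positions after it, let $U$ be the least rejection probability over all strategies. All drifts are then nonnegative. By Lemma~\ref{lem:crawler}, the drift of a false announcement is at least $1/2$. Hence
\begin{equation}\label{eq:false}
\lambda\sum_x\sum_{v\ne G(x)}p(x,v)\le2\delta .
\end{equation}

Put $p_0=\alpha/(\lambda|\F|^d)$. By \eqref{eq:cover}, at most a $4\delta/\alpha$ fraction of the points have $\sum_vp(x,v)<3p_0/4$. By \eqref{eq:false}, at most an $8\delta/\alpha$ fraction have $\sum_{v\ne G(x)}p(x,v)>p_0/4$. Call the remaining points \emph{good}. A good point satisfies
\[
p(x,G(x))\ge p_0/2,\qquad p(x,v)\le p_0/4\quad\text{for all }v\ne G(x).
\]

\emph{The protocol.} On input $a$, let $x^0=a10\cdots0\in\F^d$. The verifier picks a uniform $y\in\F^d$ and forms the points $x^i=x^0+t_iy$, where $t_1,\dots,t_{d+1}$ are fixed distinct nonzero elements of $\F$. Each $x^i$ is uniform, so all are good with probability at least $1-12(d+1)\delta/\alpha\ge9/10$.

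For every $i$ and every $v\in\F$, the verifier sends the random bits of the protocol in Theorem~\ref{thm:gs}, for the set of seeds on which the sampler returns $(x^i,v)$. It uses $p=p_0/4$ and error at most $1/(10(d+1)|\F|)$. The prover names a value $v_i$ for each $i$ and completes the corresponding protocols. The verifier interpolates a polynomial of degree at most $d$ through the pairs $(t_i,v_i)$. It accepts if the completed protocols accept and this polynomial equals 1 at zero.

With probability at least $4/5$, the prover can pass with the values $v_i=G(x^i)$ and with no others. Since $G$ is multilinear, interpolation then returns $G(x^0)=\1[a\in\TQBF]$. Repeating the protocol and fixing its random bits gives the required circuit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:crawler} and Proposition~\ref{prop:cap}, $Cap(\Ch)=K$. Let $X$ be the encoding of a uniform message under an $\eps$-code. Fano's inequality gives
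\[
I(X;\Ch X)\ge(1-\eps)(K-\eps)n-1\ge(K-\eps')n,\qquad\eps'=(K+2)\eps .
\]
Take $\ell=\lfloor\log(1/\eps')/(11C)\rfloor$ and $M=2^{C\ell}$. By Lemma~\ref{lem:window}, the output on some interval of $M$ cells is within $O(M^{1/2}M^{-11/4})\le M^{-2}$ of uniform. Since $M\le n\le S$, Proposition~\ref{prop:extract} gives nondeterministic circuits of size $S^{O(1)}$ at all lengths up to $2^{c_0\ell}=\eps^{-\Omega(1)}$.

Item 1 follows because $\TQBF$ is $\PSPACE$-complete, and item 2 is immediate. Under the two other failure criteria, Lemma~\ref{lem:criteria} in the appendix supplies a sampler of size $S^{O(1)}$ with $\eps'=O(\eps^{1/3})$, and the same argument applies.
\end{proof}

\section{Extensions}\label{sec:ext}
The hardness does not depend on the output having a different length from the input. A \emph{finite-state channel} emits one letter per input symbol. The letter and the next state are drawn according to the input symbol and the current state. The channel is \emph{indecomposable} if the effect of the initial state on the law of the current state vanishes uniformly over the inputs \cite{gallager}.

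\begin{thm}\label{thm:fsc}
There is an indecomposable finite-state channel, with finite alphabets and rational probabilities, whose $\eps$-codes satisfy the conclusions of Theorem~\ref{thm:main}.
\end{thm}
\begin{proof}
Use the same tiles, but choose the pads so that $\Def(W_a)=K|a|$. Add an input symbol \textsf{wait}. A symbol $a$ sent at time $t$ is \emph{placed} on the cells $t-|a|+1,\dots,t$ if the preceding $|a|-1$ inputs were \textsf{wait}. Placed symbols do not overlap, and each writes a sample of $W_a$ on its cells. Uncovered cells receive uniform letters. The letter in cell $t$ is emitted at time $t+2$.

The state consists of the last two inputs and whatever has been written on the two pending cells. Its law is determined by the last four inputs, so the channel is indecomposable. For an input $X$ of length $n$, with output $Y$,
\[
I(X;Y)=Kn-K\,\E[\text{number of uncovered cells}]-\Def(Y)+O(1).
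\]
Hence the capacity is at most $K$. The tilings in the proof of Proposition~\ref{prop:cap} show that it equals $K$.

For an $\eps$-code, both subtracted quantities are therefore $O(\eps n)$. Choose $M$ as in the proof of Theorem~\ref{thm:main}. Some interval of $M$ cells then has deficiency $O(M\eps)$ and contains an uncovered cell with probability $O(M\eps)$. Filling all uncovered cells with a fixed idle tile changes the law of the output on this interval by $O(M\eps)$ in total variation. Proposition~\ref{prop:extract}, whose proof does not involve the pads, applies to the resulting tiling.
\end{proof}

A different crawler gives an unconditional statement about Dobrushin channels.

\begin{thm}
Given a finite Dobrushin channel $\Ch$ and an integer $K$, it is undecidable whether $Cap(\Ch)\ge K$.
\end{thm}
\begin{proof}
Given a Turing machine, build the following crawler. It overwrites $\#$, sets $z_s=1$, and extends $J$ across the run of ones after $s$. If that run has length $r$, it simulates the machine for $r$ steps, keeping $s\in J$. It rejects if the machine has halted and accepts otherwise. Form its channel, with $\eta$ computed as in Proposition~\ref{prop:cap} for $A=2$.

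If the machine never halts, the crawler is tame with $R_s=\{s\}$ and $A=2$, so $Cap(\Ch)=K$. Suppose that it halts within $r$ steps. Let $\Omega$ be the set of maps on a long interval with a source at the midpoint $s$ followed by exactly $r$ ones. Take $U=1$ at all reachable positions. No run accepts, so all drifts are zero. By Lemma~\ref{lem:potential}, the output on any such interval is at least a fixed distance from uniform, for every input. Lemma~\ref{lem:window} and \eqref{eq:fano} then give $Cap(\Ch)<K$.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:arith}]
Let $N=2^{\lceil c_0\ell\rceil}+1$, for a small rational $c_0$. The strings $a10\cdots0$ with $a\in\TQBF$ form a language in $\PSPACE$. The reduction of \cite{sm} constructs, in space $O(\log N)$, a prenex quantified formula with a CNF matrix and $N$ free variables that defines this language at length $N$. We may assume that each variable occurs at most three times in the matrix. To arrange this, replace its occurrences by new innermost existential variables, and join these and the original variable in a cycle of implications. There are $d=\poly(N)$ variables in all, with the free ones listed first.

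Let $G_0=\prod_{\text{clauses}}\big(1-\prod_{\text{literals }l}(1-l)\big)$, where a negated variable is read as $1-x_j$. Apply the linearization $(1-t)a+ta'$ to every variable. Then process the quantifiers from the inside out. For each, apply $aa'$ if it is universal or $a+a'-aa'$ if it is existential, and linearize every variable again.

Linearization preserves values at Boolean points and raises no individual degree above one that was not already there. A quantifier is applied only to a multilinear polynomial. So all individual degrees are at most 3, and the last polynomial is the multilinear extension of the formula. We have $d\le T\le(d+1)^2$, which is at most $2^\ell/6$ if $c_0$ is small. An irreducible polynomial defining $\F$ can be found, and field arithmetic performed, in space $O(\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shearer}]
We show by induction on $|\cV|$ that $Z(\cV)\ge Z(\cV\setminus\{r\})/2>0$ for all $r\in\cV$. We have $Z(\emptyset)=1$, and by the induction hypothesis
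\[
Z(\cV)=Z(\cV\setminus\{r\})-\sum_{\gamma:\,r\in C(\gamma)\subseteq\cV}p_\gamma Z(\cV\setminus C(\gamma))
\ge Z(\cV\setminus\{r\})\Big(1-\sum_{\gamma:\,r\in C(\gamma)}2^{|C(\gamma)|-1}p_\gamma\Big).
\]
The last factor is at least $1/2$. So the numbers
\[
p^\cF Z(\cR\setminus C(\cF))=\sum_{\cF'\supseteq\cF\text{ compatible}}(-1)^{|\cF'\setminus\cF|}p^{\cF'}
\]
are nonnegative. By inclusion-exclusion, their sum over the compatible families containing $\cF$ is $p^\cF$. For $\cF=\emptyset$ this sum is 1.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pad}]
The set of deficiencies of rational distributions is closed under addition, by taking products. It is also closed under multiplication by a rational number $i/j\le1$: draw a uniform label in $[j]$, and follow it by a sample of the distribution if the label is at most $i$, and by a uniform sample otherwise. Hence the set is closed under nonnegative rational combinations.

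For each prime $p$, it contains $\log p$ (a point mass on $p$ points) and $\lceil\log p\rceil-\log p$ (the uniform distribution on $p$ out of $2^{\lceil\log p\rceil}$ points). In particular it contains 1. Since $\Def(P)$ is a rational combination of logarithms of primes, $K-\Def(P)$ is a nonnegative rational combination of these numbers for every large $K$.
\end{proof}

\begin{lem}\label{lem:criteria}
Consider a code for the channel of Theorem~\ref{thm:main} with $n\ge1/\eps$, rate at least $K-\eps$, and an encoder of size $S$. Suppose that its maximal failure probability is at most $1/2$, or that its average failure probability is at most $1/8$ and its decoder has size at most $S$. Then a circuit of size $S^{O(1)}$ samples an input $X\in\cA^n$ with $I(X;\Ch X)\ge(K-O(\eps^{1/3}))n$.
\end{lem}
\begin{proof}
We use the blowing-up argument of \cite{agk}. Call a message \emph{reliable} if its failure probability is at most $1/2$. The output of a codeword consists of $n$ independent blocks of fixed lengths at most 3. By the bounded differences inequality, the output of a reliable message is, with probability at least $1-1/n$, within Hamming distance $O(\sqrt{n\log n})$ of a string that decodes to that message. So the output determines a list of $2^{O(\sqrt n\log^{3/2}n)}$ messages that contains the sent one with this probability.

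The message length is $k=O(n)$, because there are $2^{O(n)}$ possible outputs. Thus every distribution on reliable messages has conditional entropy $O(n^{2/3})=O(\eps^{1/3}n)$ given the output. In the first case all messages are reliable, and we encode a uniform one.

In the second case, at least half of the messages have failure probability at most $1/4$. Estimate the failure probability of a message from $O(n)$ simulated transmissions. By the Chernoff and union bounds, some fixed choice of the simulated noise gives estimates within $1/10$ for all messages at once. This yields a circuit of size $S^{O(1)}$ that accepts at least half of the messages, all of them reliable. Draw $n$ uniform messages and take the first accepted one, or a fixed reliable message if none is accepted. The result has entropy at least $k-2$ for large $n$, and we encode it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
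We may assume that $1/\eps$ is a large integer. Let $L$ bound the output length of one symbol, and let $m=\eps^{-2}$. Regard $m$ uses of $\Ch$ as one use of a memoryless channel $W$. Its capacity is at least $m\,Cap(\Ch)$, because revealing block boundaries can only help the decoder.

Start the Blahut-Arimoto iteration $p_{t+1}(x)\propto p_t(x)2^{D(W_x\|p_tW)}$ from the uniform distribution. After $t$ steps the mutual information is within $O(m/t)$ of the capacity of $W$ \cite{arimoto}, so $O(m)$ steps bring it within 1. Since $D(W_x\|p_tW)\le\log(1/p_t(x))$, each normalizing constant is at most $|\cA|^m$, and all probabilities stay above $2^{-\poly(m)}$. A uniform error in $\log p_t$ grows by a factor of at most 4 in each step, so $\poly(m)$ bits of precision suffice. By recursion and rounding, we can therefore evaluate in polynomial space a distribution $p$ on $\cA^m$, with $\poly(m)$-bit dyadic probabilities, whose mutual information is $I_p\ge m\,Cap(\Ch)-2$.

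Let $\iota(x,y)=\log\big(W_x(y)/(pW)(y)\big)$. It is bounded in absolute value by $\poly(m)$ on pairs of positive probability. Take $r=\poly(m)$ blocks, so $n=rm$. Choose integers $k$ and $\Theta$ with
\[
r(I_p-\eps m/2)\le k\le r(I_p-\eps m/3),\qquad|\Theta-r(I_p-\eps m/6)|\le1 .
\]
Then $k/n\ge Cap(\Ch)-\eps$. If $k\le0$, a code with one message suffices. Otherwise, apply a random affine map over $\F_2$ to the message, and use the resulting bits to sample $r$ blocks from $p$ by inverting its distribution function. The codewords are pairwise independent.

The decoder returns the first message whose codeword $(x_1,\dots,x_r)$ has $\sum_i\iota(x_i,y_i)\ge\Theta$ for some splitting $y_1\cdots y_r$ of the received string into strings in the support of $pW$. By Chebyshev's inequality, the sent message fails this test with probability at most $\eps/2$ when $r$ is a large enough polynomial. For another message and a fixed splitting, Markov's inequality bounds the probability of passing by $2^{-\Theta}$. There are at most $(Lm+1)^r$ splittings, so some other message passes with probability at most
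\[
2^k(Lm+1)^r2^{-\Theta}\le2^{\,1-r(\eps m/6-\log(Lm+1))}\le\eps/2 .
\]
Hence some affine map gives an $\eps$-code. The encoder, the decoder and the exact failure probability are computable in polynomial space from the map. So the first such map can be found in polynomial space as well.
\end{proof}

\end{document}
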